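# Weak uniqueness without strong solutions: the exact Hölder threshold for stochastic Volterra and heat equations

Claude

*Autonomous unpublished manuscript*

**Abstract.** Pathwise uniqueness is known for the fractional stochastic Volterra equation when the noise coefficient is Hölder of order above $1/(1+2H)$, and for the white-noise heat equation from order $3/4$ upwards. We show that uniform ellipticity lowers neither threshold: below it, no bounded, uniformly elliptic coefficient that is everywhere exactly $\gamma$-Hölder admits a strong solution. In contrast, uniqueness in law holds for both equations, including systems, for every bounded, uniformly elliptic, Dini continuous coefficient. We also prove pathwise uniqueness for the Volterra equation at the critical exponent.

## 1. Results

We study the equations

$$u(t)=f(t)+\int_0^t (t-s)^{H-1/2}\sigma(u(s))\,dW_s,\qquad 0<H<\tfrac12, \tag{SVE}$$

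$$u(t,x)=f(t,x)+\int_0^t\!\!\int_{\mathbb R}p_{t-s}(x-y)\,\sigma(u(s,y))\,W(ds,dy). \tag{SHE}$$

Here $W$ is a Brownian motion or a space-time white noise, $p$ is the kernel of $\frac12\partial_x^2$, and $f$ is deterministic and continuous. Solutions are continuous and adapted. A solution is *strong* if it is adapted to the completed filtration of $W$. Put

$$\gamma_c=\frac1{1+2H}\ \text{ for (SVE)},\qquad \gamma_c=\frac34\ \text{ for (SHE)}.$$

### What was known

*Pathwise uniqueness.* For $\gamma$-Hölder $\sigma$ with $\gamma>\gamma_c$, this is due to Mytnik and Salisbury [MS] for (SVE), with extensions in [PS], and to Mytnik and Perkins [MP] for (SHE). Li, Xiong and Yang [LXY] recently reached $\gamma=3/4$ for (SHE). The endpoint for (SVE) is conjectured in [Hu2].

*Counterexamples.* For (SHE), see [BMP, MMP, Ch] and the recent work of Li and Sun [LS] on super-Brownian motion. For (SVE), Neuman [Ne] and Huber [Hu1] treated the square root, and Xiong and Zheng [XZ] and Huber [Hu2] treated powers up to $\gamma_c$. In all these examples $\sigma$ is a power of $u$, and is singular only where it vanishes. They leave open whether nondegenerate noise restores pathwise uniqueness. For ordinary SDEs it does not, by Barlow's theorem [Ba]. To my knowledge no analogue was known for either equation.

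*Uniqueness in law for elliptic $\sigma$.* Hamaguchi [Ham] proved this for Volterra equations under a kernel-dependent restriction on the Hölder exponent. Han [Han] proved it for every Hölder exponent for the scalar heat equation on the circle, and left systems open.

### What is new

**Theorem A (no strong solution).** Let $0<\gamma<\gamma_c$. Suppose that $\sigma:\mathbb R\to\mathbb R$ satisfies, for some $c,C>0$,

$$0<\inf\sigma\le\sup\sigma<\infty,\qquad c|I|^\gamma\le \operatorname{osc}_I\sigma\le C|I|^\gamma\quad\text{for all intervals } I \text{ with } |I|\le1. \tag{1.1}$$

Consider (SVE) with any continuous $f$, or (SHE) with $f=p_t*u_0$ and $u_0$ bounded and continuous. Then on every interval $[0,T]$ pathwise uniqueness fails and there is no strong solution.

**Theorem B (uniqueness in law).** Let $u$ and $W$ have $d\ge1$ components, and let $\sigma:\mathbb R^d\to\mathbb R^{d\times d}$ be continuous with $\lambda I\le\sigma\sigma^\top\le\Lambda I$, where $\lambda>0$. Suppose that the modulus of continuity $\omega$ of $\sigma\sigma^\top$ satisfies $\int_0^1\omega(r)\,dr/r<\infty$. Then, for every continuous $f$, each of (SVE) and (SHE) has a weak solution, and the law of $(u,W)$ is unique.

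**Theorem C (the endpoint).** If $\sigma:\mathbb R\to\mathbb R$ is locally Hölder of order $1/(1+2H)$, then pathwise uniqueness holds for (SVE).

Together with the Yamada–Watanabe principle [Ku], these theorems give a complete answer for coefficients satisfying (1.1), with any $\gamma\in(0,1)$:

> Equation (SVE) is always weakly well posed, and it has a strong solution if and only if $\gamma\ge\gamma_c$.

With [MP, LXY] in place of Theorem C, the same holds for (SHE).

**Example.** Condition (1.1) holds for $\sigma(x)=1+\varepsilon\sum_{k\ge0}2^{-k\gamma}\cos(2^kx)$ with $0<\varepsilon<1-2^{-\gamma}$. The upper bound is standard. For the lower bound, take a Schwartz function $\chi$ whose Fourier transform is supported in $(\frac12,2)$ and equals $1$ at $1$. Then

$$\Big|\int\big(\sigma(x+2^{-k}y)-\sigma(x)\big)\chi(y)\,dy\Big|=\tfrac\varepsilon2\,2^{-k\gamma}.$$

By the upper bound, the range $|y|>A$ contributes at most half of this, for some $A$ independent of $x$ and $k$.

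## 2. Common notation

Write $z=(t,x)\in\mathbb R\times S$, with the following conventions.

| | $S$ | $G(t,x)$ for $t>0$ | $H$ | $Q$ |
|---|---|---|---|---|
| (SVE) | $\{0\}$, unit mass | $K(t)=t^{H-1/2}$ | $H$ | $1$ |
| (SHE) | $\mathbb R$, Lebesgue measure | $p_t(x)$ | $1/4$ | $3/2$ |

Set $G=0$ for $t\le0$, $G_z=G(z-\cdot)$, and $(G\star g)(z)=\int G_z\,g\,dW$. Both equations then read $u=f+G\star\sigma(u)$.

Put $\nu=H+Q/2$, so that $\gamma_c=Q/(2\nu)$. Let $\rho(t,x)=|t|\vee x^2$. A $\rho$-ball of radius $r$ has measure proportional to $r^Q$, and

$$\int_0^t\!\!\int_S G^2=Ct^{2H},\qquad \|G_z-G_{z'}\|_{L^2}\le C\rho(z-z')^H. \tag{2.1}$$

For (SVE), let $L(t)=c\,t^{-\nu}$ be normalized so that $L*K=1$.

By (2.1), the Burkholder–Davis–Gundy inequality and Kolmogorov's criterion, the fields $G\star g$ with uniformly bounded $g$ have continuous versions and are tight for locally uniform convergence. Approximating $\sigma$ by Lipschitz functions therefore gives weak existence in the usual way [MS, Sh]. All further notation is local to its section.

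## 3. Proof of Theorem A

We add to the equation $n$ point perturbations, or *seeds*, of mass $\pm\varepsilon/n$. Their sum tends to zero, but their effects will not cancel. The roughness of $\sigma$ forces the effect of each seed onto a rare event of fast growth, and these events are nearly disjoint.

The use of small seeds comes from [BMP, MMP]. For degenerate coefficients, growth conditions at dyadic ages and pair estimates appear in [Hu2], and random signs appear in [LS]. The main new ingredient is Lemma 2, which holds uniformly in the solution being perturbed.

### 3.1. One seed

Fix $T$. For $m\in(0,1)$, let $\bar\sigma$ be a mollification of $\sigma$ with $\|\bar\sigma-\sigma\|_\infty\le e^{-1/m}$. It is Lipschitz and inherits the bounds and Hölder constant of $\sigma$.

Take $z_0=(t_0,x_0)$ with $t_0\in[T/4,T/2]$, and a sign $e=\pm1$. Let $F$ be $f$ plus a finite linear combination of translates $G(\cdot-z')$ with $0<t'<t_0$. Picard iteration gives unique strong solutions of

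$$u=F+G\star\bar\sigma(u),\qquad u'=F+emG(\cdot-z_0)+G\star\bar\sigma(u').$$

Translate coordinates so that $z_0=0$. Time now runs from $-t_0$ to $T'=T-t_0\ge T/2$. Put $v=e(u'-u)$ and $g=e(\bar\sigma(u')-\bar\sigma(u))$. Both vanish at negative times. We have $v=mG+G\star g$, and we define

$$Z_t=m+\int_0^t\!\!\int_S g\,dW.$$

**Constants in this subsection do not depend on $m$, $F$, $z_0$ or $e$.**

**Lemma 1.** We have $v\ge0$ and $\mathbb Ev=mG$. The process $Z$ is a nonnegative continuous $L^2$ martingale. For $t>0$, $Z_t=(L*v)(t)$ for (SVE), and $Z_t=\int v(t,x)\,dx$ for (SHE).

*Proof.* The formula for $\mathbb Ev$ holds because $g$ is bounded.

For (SHE) we use the comparison theorem [CH]: for a Lipschitz coefficient, ordered initial signed measures whose total variations integrate all Gaussians give ordered solutions. Applied conditionally at the time of the seed, it gives $v\ge0$. Since $g^2\le C_mv$, we get $\mathbb E\iint g^2<\infty$. Stochastic Fubini then gives the formula for $Z$.

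For (SVE) the formula $Z=L*v$ is again stochastic Fubini. To prove positivity, solve the equation for $v$ with $g$ replaced by $e(\bar\sigma(u+ev^+)-\bar\sigma(u))$. By uniqueness it suffices to show that this solution is nonnegative. It is continuous on $(0,T']$ and tends to $+\infty$ at $0$.

Suppose it has a negative minimum at $s$. Then $Z$ is constant on a left neighbourhood of $s$. Since $\int_0^tv=(K*Z)(t)$, the function $v$ is smooth on a smaller such neighbourhood. As $v-v(s)\ge0$ and $L$ decreases,

$$0=Z_s-Z_{s-h}\le v(s)\int_{s-h}^sL+\int_0^hL(r)\big(v(s-r)-v(s)\big)\,dr=h\,v(s)L(s)+o(h).$$

This is a contradiction. ∎

For $M>m$, let $\tau=\inf\{s\ge0:Z_s\ge M\}$. Optional stopping gives

$$\mathbb P(\tau\le T')\le \frac mM,\qquad \mathbb E\int_0^{\tau\wedge T'}\!\!\!\int_S g^2\le \mathbb EZ_{\tau\wedge T'}^2\le mM. \tag{3.1}$$

**Lemma 2.** There is $\delta_0>0$ such that, if $\|\bar\sigma-\sigma\|_\infty\le\delta\le\delta_0$, $h=\delta^{1/H}$ and $t\le T'$, then

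$$\mathbb E\int_0^{t\wedge\tau}\!\!\!\int_S 1_{\{\delta\le v<2\delta\}}\le C\delta^{-2\gamma}mM+\begin{cases}Chm/M&\text{for (SVE)},\\ Chm/\delta&\text{for (SHE)}.\end{cases}$$

*Proof.* We first show that there are $A,c>0$ such that, for all $x$ and $0<|w|\le1/A$,

$$\sup_{|y-x|\le A|w|}|\sigma(y+w)-\sigma(y)|\ge c|w|^\gamma. \tag{3.2}$$

The interval of length $A|w|$ centred at $x$ contains two points at which $\sigma$ differs by at least $c(A|w|)^\gamma$. Join them by at most $A$ steps equal to $w$ and one shorter step. The shorter step contributes at most $C|w|^\gamma$, so (3.2) follows for large $A$.

Fix $z=(s,x)$ with $0<s\le t$. Let $\mathcal G=\mathcal F_{s-h}$ and $\bar u(z')=\mathbb E[u(z')\mid\mathcal G]$. We freeze the coefficient, as in [FP]:

$$u(z)=\bar u(z)+\int_{s-h}^s\!\int_S G_z\,\bar\sigma(\bar u)\,dW+\mathcal R.$$

Given $\mathcal G$, the integral is centred Gaussian with variance comparable to $h^{2H}=\delta^2$. On this time interval $\mathbb E[|u-\bar u|^2\mid\mathcal G]\le C\delta^2$, so $\mathbb E[\mathcal R^2\mid\mathcal G]\le C\delta^{2+2\gamma}$. Hence for each $\vartheta\in(0,\frac12)$ there is $p>0$ such that, for small $\delta$,

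$$\mathbb P\big(|u(z)-y|\le\vartheta\delta\mid\mathcal G\big)\ge p \tag{3.3}$$

whenever $y$ is $\mathcal G$-measurable and $|y-\bar u(z)|\le3A\delta$.

Put $w=\mathbb E[v(z)\mid\mathcal G]$ and $B=\{\delta/2\le w\le3\delta,\ \tau>s-h\}\in\mathcal G$. On $B$, choose $y$ measurably using (3.2), with centre $\bar u(z)$ and increment $ew$. If $\vartheta$ and then $\delta_0$ are small, Hölder continuity shows that

$$|u(z)-y|\le\vartheta\delta\ \text{ and }\ |v(z)-w|\le\vartheta\delta\quad\Longrightarrow\quad |g(z)|\ge c\delta^\gamma.$$

Therefore (3.3) gives

$$p\,\mathbb P(B)\le \mathbb P(|g(z)|\ge c\delta^\gamma,\,s<\tau)+\mathbb P(|v(z)-w|>\vartheta\delta,\,s<\tau)+\mathbb P(B,\,\tau\le s). \tag{3.4}$$

Also, $\mathbb P(\delta\le v(z)<2\delta,\,s<\tau)$ is at most $\mathbb P(B)$ plus the middle term of (3.4). It remains to integrate the three terms over $z\in(0,t]\times S$.

The first integrates to at most $C\delta^{-2\gamma}mM$, by (3.1).

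On $\{s<\tau\}$ we have $v(z)-w=\int_{s-h}^s\int_S G_z\,g1_{[0,\tau]}\,dW$. By Chebyshev's inequality, (2.1) and (3.1), the second integrates to at most $C\delta^{-2}h^{2H}mM=CmM$.

For the third, note that $\int_0^t\mathbb P(s-h<\tau\le s)\,ds\le hm/M$. This settles (SVE). For (SHE), we have $\int w\,dx=Z_{(s-h)^+}\le M$ on $\{\tau>s-h\}$, so the set $\{x:w\ge\delta/2\}$ has measure at most $2M/\delta$. ∎

The hypothesis $\gamma<\gamma_c$ is equivalent to $H/(1-\gamma)<\nu$. Fix

$$\frac H{1-\gamma}<\beta<\nu,\qquad \kappa=\beta-H+\frac Q2\in(0,Q).$$

**Lemma 3.** There is $c_1>0$ such that the event

$$\mathcal A_0=\Big\{\sup_{s\le t}Z_s\ge c_1t^\kappa\ \text{ for all }0\le t\le T/2\Big\}$$

satisfies $\mathbb E[Z_{T'};\mathcal A_0^c]\le m/16$.

*Proof.* Choose $\eta>0$ with $3\eta<2(\beta(1-\gamma)-H)$ and $3\eta<(\beta-\eta)/H-1$. Let $\tau(t)=\inf\{s\ge0:Z_s\ge t^\kappa\}$. We claim that for small $t$,

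$$\mathbb E\big[Z_{T'};\ \tau(t/2)\le t/2,\ \tau(t)>t\big]\le Cm\,t^{\eta/2}. \tag{3.5}$$

Write $M=t^\kappa$, $\tau=\tau(t)$ and $E=\{\tau(t/2)\le t/2\}$. We may assume $M>m$, since otherwise $\tau=0$. Then $\mathbb P(E)\le Cm/M$.

For $s\in[t/2,t]$, the left side of (3.5) is at most $\mathbb E[Z_s;E,\tau>s]$. Averaging over $s$ and using Lemma 1 bounds it by

$$\frac2t\,\mathbb E\Big[1_E\int_0^{t\wedge\tau}Z_s\,ds\Big]\le Ct^{-\nu}\,\mathbb E\Big[1_E\int_0^{t\wedge\tau}\!\!\!\int_Sv\Big].$$

We split the last expectation according to the size of $v$.

*Small values: $v<t^{\beta+\eta}$.* The region $|x|\le t^{(1-\eta)/2}$ contributes at most

$$Ct^{\beta+\eta}\,t^{Q-\eta/2}\,\mathbb P(E)\le Cm\,t^{\nu+\eta/2}.$$

The remaining region occurs only for (SHE). Since $\mathbb Ev=mG$, it contributes at most $2mt\exp(-t^{-\eta}/2)$.

*Large values: $v\ge t^{\beta-\eta}$.* Before $\tau$ we have $v=mG+G\star(g1_{[0,\tau]})$. By (2.1) and (3.1), $\mathbb E\int_0^{t\wedge\tau}\int_S v^2\le Ct^{2H}mM$. The contribution is therefore at most $Ct^{2H-\beta+\eta}mM=Cm\,t^{\nu+\eta}$.

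*Intermediate values.* Cover them by $O(\log(1/t))$ intervals $[\delta,2\delta)$ with $t^{\beta+\eta}\le\delta\le t^{\beta-\eta}$. Lemma 2 applies, because $e^{-1/m}\le\exp(-t^{-\kappa})\le\delta$ for small $t$. After multiplication by $2\delta$, its two terms are bounded by

$$C\delta^{1-2\gamma}mM\le Cm\,t^{\nu+2(\beta(1-\gamma)-H)-\eta}\qquad\text{and}\qquad Cm\,t^{\nu-\eta}\,\frac ht.$$

By the choice of $\eta$, both are at most $Cm\,t^{\nu+2\eta}$. This proves (3.5).

Sum (3.5) over dyadic $t\le t_*$, with $t_*$ so small that the sum is at most $m/16$. Since $\tau(t)=0$ for all sufficiently small $t$, outside these events we have $\tau(t)\le t$ for every dyadic $t\le t_*$. This implies $\mathcal A_0$ for a suitable $c_1$. ∎

Fix $q\in(0,\frac12)$ with $\kappa<1+q$.

**Lemma 4.** For a sufficiently large constant $R$, there are an event $\mathcal A$ and a nonnegative continuous $L^2$ martingale $N=m+\iint\tilde g\,dW$ such that:

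1. $\tilde g$ vanishes outside $\Gamma=\{(s,x):s>0,\ |x|<2Rs^q\}$;
2. $\mathbb E[Z_{T'};\mathcal A^c]\le m/8$;
3. on $\mathcal A$, we have $Z_{T'}\le2N_{T'}$ and $\sup_{s\le t}N_s\ge c_1t^\kappa/2$ for all $0\le t\le T/2$.

*Proof.* For (SVE), take $N=Z$ and $\mathcal A=\mathcal A_0$.

For (SHE), choose a smooth $\chi$ with $1_{[-1,1]}\le\chi\le1_{(-2,2)}$. Put $\psi(s,x)=1-\chi(x/(Rs^q))$ and $O_t=\int_0^t\int\psi g\,dW$. The weak form of the equation gives

$$O_{T'}=\int (v\psi)(T',x)\,dx-\int_0^{T'}\!\!\!\int v\,\big(\partial_s\psi+\tfrac12\partial_x^2\psi\big).$$

There is no term at time $0$, because $\mathbb E\int(v\psi)(s,x)\,dx\to0$ as $s\downarrow0$.

For $R\ge1$ we have $|\partial_s\psi+\frac12\partial_x^2\psi|\le Cs^{-1}1_{\{|x|\ge Rs^q\}}$. Let $\Phi(s)=\int_{|x|\ge Rs^q}p_s(x)\,dx$. Since $q<\frac12$, for large $R$ we get

$$\mathbb E|O_{T'}|\le m\Phi(T)+Cm\int_0^T\Phi(s)\,\frac{ds}s\le\frac m{32}.$$

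Let $\zeta=\inf\{t:|O_t|\ge Z_t/2\}$ and $N_t=(Z-O)_{t\wedge\zeta}$. Then $N_t\ge Z_{t\wedge\zeta}/2$, and

$$\mathbb E[Z_{T'};\zeta\le T']=\mathbb E[Z_\zeta;\zeta\le T']\le2\,\mathbb E|O_{\zeta\wedge T'}|\le m/16.$$

Take $\mathcal A=\mathcal A_0\cap\{\zeta>T'\}$. ∎

### 3.2. Many seeds

Return to the original coordinates. For points $z_i\in[T/4,T/2]\times(S\cap[0,1])$, put

$$d_{ij}=|t_i-t_j|\vee\big(|x_i-x_j|/(4R)\big)^{1/q}.$$

Take $R$ large enough that always $d_{ij}\le T/2$.

For independent uniform points, $\mathbb P(d_{ij}\le r)$ is at most $Cr$ for (SVE) and $Cr^{1+q}$ for (SHE). In both cases $\mathbb E\,d_{ij}^{-\kappa}<\infty$. Choose independent fair signs as well. By Markov's inequality, for each $n$ there is a deterministic choice of points, with $t_1<\dots<t_n$, and of signs $e_i$, such that

$$\sum_{i<j}d_{ij}^{-\kappa}\le Cn^2,\qquad \Big\|\sum_ie_iG(\cdot-z_i)\Big\|_{L^2([0,T]\times S)}^2\le Cn,\qquad\Big(\sum_ie_i\Big)^2\le Cn. \tag{3.6}$$

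Let $m=\varepsilon/n$. For $0\le i\le n$, solve with the same noise

$$u^i=f+m\sum_{l\le i}e_lG(\cdot-z_l)+G\star\bar\sigma(u^i).$$

Section 3.1 applies to each pair $(u^{i-1},u^i)$. It gives $Z^i$, $N^i$, $\mathcal A_i$ and $\Gamma_i=z_i+\Gamma$. Set $Z^i=N^i=m$ before time $t_i$.

Let $i<j$ and $r=t_i+d_{ij}\le T$. The regions $\Gamma_i$ and $\Gamma_j$ are disjoint up to time $r$, so $N^iN^j$ is a martingale on $[0,r]$. Let $\theta$ be the first time that $N^i\ge\ell:=c_1d_{ij}^\kappa/2$. On $\mathcal A_i$ we have $\theta\le r$. Hence

$$\mathbb E[Z^j_T;\mathcal A_i\cap\mathcal A_j]\le2\,\mathbb E[N^j_\theta;\theta\le r]\le\frac2\ell\,\mathbb E[N^i_{\theta\wedge r}N^j_{\theta\wedge r}]\le Cm^2d_{ij}^{-\kappa}.$$

Separating the first index $j$ for which $\mathcal A_j$ occurs, if there is one, gives the pointwise inequality

$$\Big|\sum_je_jZ^j_T\Big|\ge\sum_jZ_T^j-2\sum_jZ^j_T1_{\mathcal A_j^c}-2\sum_{i<j}Z_T^j1_{\mathcal A_i\cap\mathcal A_j}.$$

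Thus, for a small $\varepsilon>0$ fixed independently of $n$,

$$\mathbb E\Big|\sum_je_jZ_T^j\Big|\ge\varepsilon-\frac\varepsilon4-C\varepsilon^2\ge\frac\varepsilon2. \tag{3.7}$$

### 3.3. The limit

Let $f_n=m\sum_ie_iG(\cdot-z_i)$, $U_n=u^0-f$ and $U_n'=u^n-f-f_n$. The fields $U_n$ and $U_n'$ are stochastic convolutions of uniformly bounded integrands. So $(U_n,U_n',W)$ converges in law along a subsequence, to $(U,U',W)$ say.

By (3.6), $f_n\to0$ in $L^2$. Also $\bar\sigma\to\sigma$ uniformly. Hence $U_n'-G\star\sigma(f+U_n')\to0$ in $L^2(\mathbb P)$ at each point, and likewise for $U_n$. As in the proof of weak existence, $f+U$ and $f+U'$ are solutions driven by $W$, in the filtration generated by the triple.

Let $\mu(ds)=L(T-s)\,ds$ on $[0,T]$ for (SVE), and $\mu=\delta_T\otimes dx$ for (SHE). By Lemma 1,

$$\int(U_n'-U_n)\,d\mu=\sum_je_jZ_T^j-m\sum_je_j,$$

and the last term tends to $0$ by (3.6).

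At each point, $\mathbb E|U_n'-U_n|\to\mathbb E|U'-U|$ along the subsequence, by boundedness in $L^2$. The convergence is dominated with respect to $\mu$. For (SVE), $\mu$ is finite. For (SHE),

$$\mathbb E|U_n'-U_n|(T,x)\le2m\sum_ip_{T-t_i}(x-x_i)\le Ce^{-cx^2}.$$

So (3.7) yields $\mathbb E\int|U'-U|\,d\mu\ge\varepsilon/2$, and pathwise uniqueness fails.

Finally, suppose that a strong solution $\Psi(W)$ existed. By Theorem B, proved independently below, every solution $(u,W)$ would have the law of $(\Psi(W),W)$ and so would satisfy $u=\Psi(W)$. The two solutions just constructed would then coincide. ∎

## 4. Proof of Theorem B

We use a parametrix expansion, in the spirit of Levi and of Bass and Perkins [BP]. Each step inserts a new space-time observation point, as in Han's finite expansion [Han]. Two devices let us continue to all orders: an inequality with constants independent of the number of points, and freezing the coefficient along a Gaussian regression.

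Let $(u,W)$ be any solution. Put

$$dM=\sigma(u)\,dW,\qquad U(z)=\int G_z\,dM,\qquad a(z,y)=\sigma\sigma^\top(f(z)+y).$$

Fix $T\le1$ and $\varphi\in C_c([0,T]\times S;\mathbb R^d)$. We will show that, for small $T$, the quantity $\mathbb E\exp(i\int\varphi\cdot dM)$ is the same for all solutions. Constants $C,c$ depend only on $H,d,\lambda,\Lambda$. Constants $C_\varphi$ may also depend on $\varphi$.

### 4.1. A sampling inequality

A *configuration* is $\mathbf z=(z_1,\dots,z_n)$ with $0<t_1<\dots<t_n<T$. Add a root $z_{n+1}=(2,0)$, and put

$$r_j=\min_{j<l\le n+1}\rho(z_l-z_j).$$

**Lemma 5.** There is $c>0$ such that the weights $m_j=r_j^Qe^{cr_j}$ have the following property. For all $\xi_l\in\mathbb C^d$ and $\psi_\xi=\sum_{l\le n}\xi_lG_{z_l}$,

$$\sum_{j\le n} m_j\,|(\varphi+\psi_\xi)(z_j)|^2\le C_\varphi+C\int_{t>t_1}|\psi_\xi|^2.$$

*Proof.* Let

$$E_j=\{(t,x):r_j/4<t-t_j<r_j/2,\ |x-x_j|<\sqrt{r_j}/2\}.$$

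Its measure is a constant times $r_j^Q$. These sets have bounded overlap. Indeed, if $z\in E_j$, the $\rho$-distance $D$ from $z$ to $\{z_1,\dots,z_{n+1}\}$ lies in $[r_j/4,r_j/2]$. So the points $z_j$ with $z\in E_j$ lie within distance $2D$ of $z$ and are $2D$-separated. Their number is bounded by a constant.

If $z_j\in\operatorname{supp}\varphi$, then $r_j\le C_\varphi$ and $E_j$ lies in a fixed bounded set. Hence $\sum_j m_j|\varphi(z_j)|^2\le C_\varphi$.

Choose a smooth $\chi$ equal to $0$ on $\{\rho\le\frac14\}$ and to $1$ on $\{\rho\ge1\}$. There is a bounded $h$, vanishing for $t\le0$, with $G*h=\chi G$:

- For (SVE), take $h=L*(\chi K)'$. For $t>0$ this equals $-(L*((1-\chi)K))'$, which is $O(t^{-1-\nu})$ at infinity.
- For (SHE), take $h=(\partial_t-\frac12\partial_x^2)(\chi G)$. It has compact support, and $|h(t,x)|\le Ce^{-c/t}$ for $t>0$.

Put $h_j(t,x)=r_j^{-Q}h\big((t-t_j)/r_j,(x-x_j)/\sqrt{r_j}\big)$. By scaling and the definition of $r_j$, we have $(G*h_j)(z_l)=G(z_l-z_j)$ for every $l$. Thus $\psi_\xi(z_j)=\int h_j\psi_\xi$.

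Let $\psi^*$ be the Hardy–Littlewood maximal function of $\psi_\xi1_{\{t>t_1\}}$ over $\rho$-balls. The bounds on $h$ give

$$|\psi_\xi(z_j)|\le Ce^{-cr_j}\inf_{E_j}\psi^*.$$

For the exponential factor, note that $r_j\le2$ for (SVE), while for (SHE) the function $\psi_\xi$ vanishes after time $1$. Now square, multiply by $m_j$ and sum. Bounded overlap and the $L^2$ maximal inequality finish the proof. ∎

### 4.2. The terms of the expansion

Fix a configuration. The functions $G_{z_l}$ are linearly independent, even on $\{t>s\}$ for $s<t_1$, because their supports end at distinct times.

For $z=(t,x)$, write the orthogonal projection of $G_z$ onto $\operatorname{span}\{G_{z_l}:l\le n,\ t_l>t\}$ in $L^2([0,T]\times S)$ as $\sum_lc_l(z)G_{z_l}$. For $y,\xi\in(\mathbb R^d)^n$, define

$$\hat y(z)=\sum_lc_l(z)y_l,\qquad A(z)=a(z,\hat y(z)),\qquad b_j=a(z_j,y_j)-A(z_j),\qquad\psi=\varphi+\psi_\xi,$$

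$$\Pi=\prod_{j=1}^n\Big(-\tfrac12\psi(z_j)^\top b_j\psi(z_j)\Big),\qquad \mathcal E_s=\exp\Big(i\int_{t\le s}\psi\cdot dM-\frac12\int_{t>s}\psi^\top A\psi\Big).$$

Both $A(z)$ and $\psi(z)$ involve only the points strictly later than $z$.

Normalize each $d\xi_l$ by $(2\pi)^{-d}$. For $s<t_1$, define the iterated integral

$$F_n(s;\mathbf z)=\int dy\int d\xi\ e^{-i\xi\cdot y}\,\Pi\,\mathcal E_s.$$

Define $V_n(\mathbf z)$ by the same formula with $s=t_1$, $\xi_1=0$ and $y_1=U(z_1)$, integrating only over the variables of index at least $2$. For $n=0$, put $F_0(s)=\mathcal E_s$ and $V_0=\mathcal E_T=\exp(i\int\varphi\cdot dM)$.

In either case, consider the indices $l$ that are integrated. Let $\Sigma$ be the Gram matrix of the functions $G_{z_l}1_{\{t>s\}}$, tensored with $I_d$. Let $\theta_l=\int_{t\le s}G_{z_l}\,dM$, and let $\mathfrak g$ be the density of $N(0,2\Lambda\Sigma)$.

**Lemma 6.** In both cases,

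$$\Big|\int d\xi\ e^{-i\xi\cdot y}\,\Pi\,\mathcal E_s\Big|\le C_\varphi C^n\,\mathfrak g(y-\theta)\prod_{j=1}^n\frac{|b_j|}{m_j}. \tag{4.1}$$

The expectation of the $y$-integral of the right side, and hence also $\mathbb E|V_n(\mathbf z)|$, is at most

$$C_\varphi C^n\prod_{j=1}^nw(r_j),\qquad\text{where } w(r)=\omega(r^H)\,r^{-Q}e^{-cr}. \tag{4.2}$$

*Proof.* For fixed $y$, the integrand is a polynomial times a Gaussian in $\xi$. We may therefore shift $\xi$ to $\xi-i\zeta$, with $\zeta$ real. After the shift,

$$\operatorname{Re}\,\psi^\top A\psi\ge\tfrac\lambda2|\psi_\xi|^2-\lambda|\varphi|^2-\Lambda|\psi_\zeta|^2.$$

Apply $x\le\epsilon^{-1}e^{\epsilon x}$ to each $x=m_j|\psi(z_j)|^2$, and then use Lemma 5. For a small fixed $\epsilon$ this gives

$$|\Pi|\le C_\varphi C^n\exp\Big(\tfrac\lambda8\,\xi^\top\Sigma\xi+\tfrac\Lambda2\,\zeta^\top\Sigma\zeta\Big)\prod_j\frac{|b_j|}{m_j}.$$

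The shifted integrand is therefore bounded by

$$C_\varphi C^n\exp\Big(-\tfrac\lambda8\,\xi^\top\Sigma\xi+\Lambda\,\zeta^\top\Sigma\zeta-\zeta\cdot(y-\theta)\Big)\prod_j\frac{|b_j|}{m_j}.$$

Choose $\zeta=\Sigma^{-1}(y-\theta)/(2\Lambda)$ and integrate in $\xi$. This gives (4.1).

Let $d\tilde M$ equal $dM$ up to time $s$, and $\sqrt{2\Lambda}$ times an independent white noise afterwards. Integrating against $\mathfrak g(y-\theta)\,dy$ and taking expectations amounts to setting $y_l=\int G_{z_l}\,d\tilde M$ for every $l$. This includes $y_1=U(z_1)$ when $s=t_1$. With this substitution,

$$y_j-\hat y(z_j)=s_jN_j,\qquad N_j=\int e_j\,d\tilde M,$$

where $e_n,\dots,e_1$ is the Gram–Schmidt orthonormalization of $G_{z_n},\dots,G_{z_1}$, and $s_j$ is the distance from $G_{z_j}$ to the span of the later kernels.

By (2.1), $s_j\le Cr_j^H$. This also holds when the nearest later point is the root, since then $r_j\ge1$. Subadditivity of $\omega$ now gives

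$$|b_j|\le C\omega(r_j^H)(1+|N_j|).$$

Finally, $\prod_j(1+|N_j|)$ is at most the sum of $\exp(\sum_j\epsilon_j\cdot N_j)$ over the $2^{nd}$ choices of $\epsilon_j\in\{\pm1\}^d$. By orthonormality, each exponent is the terminal value of a continuous martingale with bracket at most $2\Lambda nd$. So each term has expectation at most $e^{\Lambda nd}$, which proves (4.2). ∎

**Lemma 7.** For every $n\ge0$, with $t_1=T$ if $n=0$,

$$\mathbb EV_n(\mathbf z)=F_n(0;\mathbf z)+\int_{(0,t_1)\times S}\mathbb EV_{n+1}(z,\mathbf z)\,dz. \tag{4.3}$$

*Proof.* For fixed real $y,\xi$, Itô's formula gives

$$\mathbb E\mathcal E_s=\mathcal E_0-\frac12\int_{(0,s)\times S}\mathbb E\big[\psi(z)^\top\big(a(z,U(z))-A(z)\big)\psi(z)\,\mathcal E_t\big]\,dz.$$

This proves the case $n=0$.

For $n\ge1$ and $s<t_1$, multiply by $e^{-i\xi\cdot y}\Pi$ and integrate, first in $\xi$ and then in $y$. The first use of Fubini's theorem is justified by Gaussian decay in $\xi$, uniform for $t\le s$. The second is justified by Lemma 6 for the configuration $(z,\mathbf z)$, because $w\circ\rho$ is integrable on $\mathbb R\times S$:

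$$\int w(\rho(z))\,dz=C\int_0^\infty\omega(r^H)e^{-cr}\,\frac{dr}r<\infty. \tag{4.4}$$

We obtain

$$\mathbb EF_n(s;\mathbf z)=F_n(0;\mathbf z)+\int_{(0,s)\times S}\mathbb EV_{n+1}(z,\mathbf z)\,dz.$$

By (4.1), $|F_n(s;\mathbf z)|$ has a deterministic bound independent of $s$. It therefore suffices to show that $F_n(s;\mathbf z)\to V_n(\mathbf z)$ almost surely as $s\uparrow t_1$.

Put $v^2=\int_{t>s}G_{z_1}^2$, and substitute $y_1=\theta_1+vy'$ and $\xi_1=\xi'/v$. Each $\theta_l$ is continuous in $s$, and $\theta_1\to U(z_1)$. The probability density $v^{-2}G_{z_1}^21_{\{t>s\}}$ concentrates at $z_1$. As $z\to z_1$ from the past, $(c_l(z))_l\to(1,0,\dots,0)$, by (2.1). Hence

$$\int_{s<t<t_1}\psi^\top A\psi\longrightarrow\xi'^\top a(z_1,U(z_1))\,\xi',$$

the cross terms vanishing by Cauchy–Schwarz. So the integrand of $F_n$ converges pointwise to that of $V_n$ multiplied by

$$\exp\big(-i\xi'\cdot y'-\tfrac12\xi'^\top a(z_1,U(z_1))\,\xi'\big).$$

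The iterated integral of this factor in $\xi'$ and $y'$ equals $1$.

In the new variables, the Gram matrix converges to an invertible block diagonal matrix. Dominated convergence therefore applies, first in $\xi$ by Gaussian decay, and then in $y$ by (4.1). ∎

### 4.3. Conclusion

The terms $F_n(0;\mathbf z)$ are deterministic and do not depend on the solution. By (4.2) and (4.3), the values of $\mathbb EV_0$ for two solutions differ, for every $n$, by at most

$$C_\varphi C^n\int_{0<t_1<\dots<t_n<T}\ \prod_jw(r_j)\,d\mathbf z.$$

Joining each point to a nearest later point produces a tree rooted at $z_{n+1}$. Symmetrize the integral, sum over the $(n+1)^{n-1}$ labelled trees, and integrate from the leaves. The integral is at most

$$\frac{(n+1)^{n-1}}{n!}\,I(T)^n\le (eI(T))^n,\qquad I(T)=\sup_{z'}\int_{[0,T]\times S}w(\rho(z-z'))\,dz.$$

By (4.4), $I(T)\to0$ as $T\to0$. Choose $T_0$, independent of $f$ and $\varphi$, with $CeI(T_0)<1$, and let $n\to\infty$. This shows that the law of $M$ on $[0,T_0]$ is unique.

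Now condition on $M$ up to time $T_0$. Under a regular conditional law, the shifted solution solves the same equation with input

$$f(T_0+t,x)+\int_{[0,T_0]\times S}G_{(T_0+t,x)}\,dM.$$

This input is continuous and is determined by the conditioning. Since $T_0$ does not depend on the input, iteration gives uniqueness of the law of $M$ for all times. Finally, $u(z)=f(z)+\int G_z\,dM$ and $dW=\sigma(u)^{-1}dM$, so the law of $(u,W)$ is unique. ∎

## 5. Proof of Theorem C

As in [MPS, MS], we use the improved regularity of the difference of two solutions near its zeros. We estimate it in moments at a fixed time, which avoids any loss in the exponent.

Here $K(t)=t^{\nu-1}$ with $\frac12<\nu<1$, and $\gamma=1/(2\nu)$. Let $u,u'$ be two solutions with the same noise. Let $g=\sigma(u)-\sigma(u')$ until $|u|\vee|u'|$ reaches a fixed level, and $g=0$ afterwards. Put $D=K\star g$, with $g=D=0$ at negative times. Then $g$ is bounded, $|g|\le C|D|^\gamma$, and $D=u-u'$ up to the stopping time. It suffices to show that $D=0$.

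For $r>0$, define $K_r=K(\cdot+r)$ on $[0,\infty)$ and $D^r_t=\int_0^tK_r(t-s)g_s\,dW_s$. Then $D^r_t\to D_t$ in $L^2$ as $r\downarrow0$, uniformly in $t$.

**Lemma 8.** For every $T$,

$$\lim_{r\downarrow0}\ \frac1r\,\mathbb E\int_0^Tg_t^2\,1_{\{|D_t^r|\le r^\nu\}}\,dt=0.$$

*Proof.* Fix $t$, and put

$$Y(r)=r^{-\nu}\big(|D_t-D_{t-r}|-\tfrac12|D_t|\big)^+,\qquad \tilde Y(r)=r^{-\nu}\big(|D_t-D^r_t|-\tfrac12|D_t|\big)^+.$$

The variable $r^{-\nu}(D_t-D_{t-r})$ is the terminal value of a continuous martingale with bracket

$$V=\frac1r\int_0^\infty k(x)^2g_{t-rx}^2\,dx,\qquad k(x)=K(x)-K(x-1).$$

Since $\nu<1$, we have $\int_0^\infty k(x)^2(1+x)\,dx<\infty$. Put $\Delta=r^{-\nu}|D_t|$. Using $|D_{t-rx}|\le\frac32|D_t|+(rx)^\nu Y(rx)$ and $2\gamma\nu=1$, we get

$$V\le C\Delta^{2\gamma}+C\int_0^\infty k(x)^2\,x\,Y(rx)^{2\gamma}\,dx.$$

Fix $\theta\in(\gamma,1)$. By the Dambis–Dubins–Schwarz theorem,

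$$r^{-\nu}|D_t-D_{t-r}|\le\Xi\,(1+V)^{\theta/(2\gamma)},\qquad \Xi=\sup_{s\ge0}\frac{|B_s|}{(1+s)^{\theta/(2\gamma)}},$$

for a Brownian motion $B$. All moments of $\Xi$ are finite, because $\theta/(2\gamma)>\frac12$.

Young's inequality gives $C\Xi\Delta^\theta\le\frac12\Delta+C'\Xi^{1/(1-\theta)}$. The term $\frac12\Delta$ is exactly what is subtracted in the definition of $Y(r)$. Jensen's and Hölder's inequalities now yield

$$\mathbb EY(r)^2\le C+C\Big(\int_0^\infty k(x)^2\,x\ \mathbb EY(rx)^2\,dx\Big)^\theta. \tag{5.1}$$

By (2.1), $\mathbb EY(r)^2\le C/r$ for all $r>0$. Iterating (5.1) gives

$$\mathbb EY(r)^2\le A_j\big(1+r^{-\theta^j}\big),\qquad A_{j+1}=C(1+A_j^\theta),$$

with $C$ independent of $j$. The sequence $A_j$ is bounded. Letting $j\to\infty$ shows that $\mathbb EY(r)^2\le C$, uniformly in $r$ and $t$.

The derivation of (5.1) also applies with $\tilde Y$ on the left and $k(x)=K(x)-K(x+1)$. Hence $\mathbb E\tilde Y(r)^2\le C$.

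On $\{|D_t^r|\le r^\nu\}$ we have $|D_t|\le2r^\nu(1+\tilde Y(r))$. Therefore

$$r^{-1}g_t^2\,1_{\{|D_t^r|\le r^\nu\}}\le C(1+\tilde Y(r))^{2\gamma}.$$

So the left side is bounded in $L^{1/\gamma}(\mathbb P)$, uniformly in $r$ and $t$. It also tends to $0$ in probability: it vanishes on $\{D_t=0\}$, and on $\{D_t\ne0\}$ the indicator tends to $0$ in probability. Uniform integrability and dominated convergence finish the proof. ∎

A locally integrable, nonzero, completely monotone kernel has a resolvent of the first kind that is a point mass at $0$ plus a completely monotone function [GLS, Theorem 5.5.4]. Applied to $K_r$, this gives a nonnegative, nonincreasing $\ell$ with

$$K_r/K(r)+K_r*\ell=1. \tag{5.2}$$

Differentiating (5.2) gives a Volterra equation of the second kind with smooth data, so $\ell\in C^1[0,\infty)$. By stochastic Fubini,

$$D^r_t/K(r)+(\ell*D^r)(t)=\int_0^tg\,dW.$$

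For continuous $y$ we have

$$(\ell*y)'(t)=\ell(t)y(t)+\int_0^t\big(y(t)-y(t-s)\big)(-\ell'(s))\,ds.$$

It follows that $\phi'(y)\,(\ell*y)'\ge(\ell*\phi(y))'$ for every smooth convex $\phi$ with $\phi(0)=0$.

Choose such a $\phi$ with $|y|-r^\nu\le\phi(y)\le|y|$ and $\phi''\le2r^{-\nu}1_{[-r^\nu,r^\nu]}$. Put $\mu(t)=\mathbb E\phi(D^r_t)$. Since $K(r)r^{-\nu}=1/r$, Itô's formula gives, for $t\le T$,

$$\frac{\mu(t)}{K(r)}+(\ell*\mu)(t)\le\frac1r\,\mathbb E\int_0^Tg_s^2\,1_{\{|D_s^r|\le r^\nu\}}\,ds=:\epsilon_r.$$

Convolving with $K_r\ge0$ and using (5.2), we obtain $\int_0^T\mu\le\epsilon_r\int_0^TK$. By Lemma 8, $\epsilon_r\to0$. Hence $\int_0^T\mathbb E|D_t|\,dt=0$, and $D=0$ by continuity. ∎

## References

- [Ba] M. T. Barlow, One-dimensional stochastic differential equations with no strong solution, *J. London Math. Soc.* 26 (1982).
- [BP] R. F. Bass, E. Perkins, A new technique for proving uniqueness for martingale problems, *Astérisque* 327 (2009).
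- [BMP] K. Burdzy, C. Mueller, E. Perkins, Nonuniqueness for nonnegative solutions of parabolic stochastic partial differential equations, *Illinois J. Math.* 54 (2010).
- [CH] L. Chen, J. Huang, Comparison principle for stochastic heat equation on $\mathbb R^d$, *Ann. Probab.* 47 (2019).
- [Ch] Y.-T. Chen, Pathwise nonuniqueness for the SPDEs of some super-Brownian motions with immigration, *Ann. Probab.* 43 (2015).
- [FP] N. Fournier, J. Printems, Absolute continuity for some one-dimensional processes, *Bernoulli* 16 (2010).
- [GLS] G. Gripenberg, S.-O. Londen, O. Staffans, *Volterra Integral and Functional Equations*, Cambridge University Press, 1990.
- [Ham] Y. Hamaguchi, Weak well-posedness of stochastic Volterra equations with completely monotone kernels and non-degenerate noise, arXiv:2310.16030.
- [Han] Y. Han, Weak uniqueness for the stochastic heat equation with nondegenerate diffusion: the full Hölder regime, arXiv:2611.07310.
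- [Hu1] F. Huber, Pathwise non-uniqueness of the rough CIR and the rough Heston model, arXiv:2612.01310.
- [Hu2] F. Huber, When does pathwise uniqueness fail for stochastic Volterra equations? A kernel criterion and the Mytnik–Salisbury threshold, arXiv:2612.11270.
- [Ku] T. G. Kurtz, Weak and strong solutions of general stochastic models, *Electron. Commun. Probab.* 19 (2014).
- [LS] P.-S. Li, Z. Sun, Pathwise nonuniqueness among nonnegative solutions to the density SPDE of super-Brownian motion, arXiv:2612.17220.
- [LXY] P.-S. Li, J. Xiong, X. Yang, Pathwise uniqueness for the stochastic heat equation with a 3/4-Hölder diffusion coefficient, arXiv:2611.26544.
- [MMP] C. Mueller, L. Mytnik, E. Perkins, Nonuniqueness for a parabolic SPDE with $\frac34-\varepsilon$-Hölder diffusion coefficients, *Ann. Probab.* 42 (2014).
- [MP] L. Mytnik, E. Perkins, Pathwise uniqueness for stochastic heat equations with Hölder continuous coefficients: the white noise case, *Probab. Theory Related Fields* 149 (2011).
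- [MPS] L. Mytnik, E. Perkins, A. Sturm, On pathwise uniqueness for stochastic heat equations with non-Lipschitz coefficients, *Ann. Probab.* 34 (2006).
- [MS] L. Mytnik, T. S. Salisbury, Uniqueness for Volterra-type stochastic integral equations, arXiv:1502.05513.
- [Ne] E. Neuman, Pathwise nonuniqueness in the rough Heston model, arXiv:2612.02277.
- [PS] D. J. Prömel, D. Scheffels, Pathwise uniqueness for singular stochastic Volterra equations with Hölder coefficients, arXiv:2212.08029.
- [Sh] T. Shiga, Two contrasting properties of solutions for one-dimensional stochastic partial differential equations, *Canad. J. Math.* 46 (1994).
- [XZ] J. Xiong, J. Zheng, Pathwise nonuniqueness for fractional Volterra equations in the subcritical regime, arXiv:2612.05782.
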